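\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath,enumitem,hyperref}
\usepackage[centering,top=3cm,bottom=2.5cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\bx}{\mathbf x}
\newcommand{\ba}{\mathbf a}
\newcommand{\wed}{{\textstyle\bigwedge}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newcommand{\step}[2]{\smallskip\noindent\textbf{Step #1.} \emph{#2}\ }
\numberwithin{equation}{section}

\title[Exponential mixing of all orders for smooth homogeneous extensions]{Exponential mixing implies exponential mixing of all orders for smooth homogeneous extensions}
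\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37A25, 37D20, 37D25, 37H15, 60F10}
\keywords{Multiple mixing, CLT, linear cocycle, Lyapunov exponents, large deviations}

\begin{document}

\begin{abstract}
We prove that exponential mixing implies exponential mixing of all orders, and hence the central limit theorem, for every $\mathcal C^\infty$ extension of a volume-preserving Anosov diffeomorphism by affine maps of a compact homogeneous space. The Lie group is arbitrary and partial hyperbolicity is not assumed. The proof combines two general results. First, the implication holds for any $\mathcal C^{1+\beta}$ diffeomorphism preserving a smooth measure whose derivative has exponential large deviations. Second, \emph{every} $\mathcal C^\infty$ linear cocycle over a volume-preserving $\mathcal C^\infty$ Anosov diffeomorphism has exponential large deviations for all its Lyapunov exponents, with no bunching or irreducibility assumption. The same argument gives exponential large deviations for all fibre-bunched H\"older cocycles, in every dimension.
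\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $F$ be a diffeomorphism of a closed manifold $M$ which preserves a probability measure $\mu$. Whether the sums
$$S_n\phi:=\sum_{t=0}^{n-1}\phi\circ F^t$$
behave like sums of independent random variables depends on how fast observations made at distant times decouple. For integers $t_1<\dots<t_q$, put $\Delta:=\min_i(t_{i+1}-t_i)$. The system $(F,\mu)$ is \emph{exponentially mixing of order $q$} if there are $C,c>0$ such that
\begin{equation}\label{eq:mix}
\Big|\mu\Big(\prod_{i=1}^q\phi_i\circ F^{t_i}\Big)-\prod_{i=1}^q\mu(\phi_i)\Big|\le Ce^{-c\Delta}\prod_{i=1}^q\|\phi_i\|_{\mathcal C^1}
\end{equation}
for all such times and all $\phi_i\in\mathcal C^1(M)$. \emph{Exponential mixing} refers to the case $q=2$. Bj\"orklund and Gorodnik \cite{BG} proved that if \eqref{eq:mix} holds for every $q$, then $S_n\phi/\sqrt n$ satisfies the central limit theorem (CLT) for every centred $\phi\in\mathcal C^1(M)$.

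Bassols Cornudella and Castro \cite{BC} recently showed that, for general invariant measures, no finite order implies either all orders or the CLT. Their measures are carried by horseshoes, and they leave open the case of smooth measures.

In this paper, we show that for smooth measures the passage from order two to all orders is governed by the large deviations of the derivative. We then prove a large deviation theorem valid for all smooth linear cocycles over a hyperbolic base. Together, these results settle the problem for $\mathcal C^\infty$ homogeneous extensions of Anosov diffeomorphisms.

\subsection{Multiple mixing for smooth measures}
Dolgopyat, Kanigowski and Rodriguez Hertz \cite{DKRH} proved that an exponentially mixing $\mathcal C^{1+\beta}$ diffeomorphism preserving a smooth measure is Bernoulli. It is therefore mixing of all orders, but their proof gives no rate. The following question comes from \cite{DKRH,DDKN} and is the first open question on exponential mixing in \cite{BC}.

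\begin{question}\label{q}
Let $F$ be a smooth diffeomorphism which is exponentially mixing with respect to a smooth measure. Is it exponentially mixing of all orders? Does it satisfy the CLT?
\end{question}

Dolgopyat \cite{D} obtained multiple mixing for partially hyperbolic systems whose unstable leaves equidistribute at a uniform rate. Without partial hyperbolicity, the difficulty pointed out in \cite{DKRH} is that the multiplicative ergodic theorem has no rate. Theorem~\ref{thm:B} shows that this is the only difficulty, in every dimension and with zero exponents allowed.

\subsection{Homogeneous extensions}
Skew products over Anosov maps with homogeneous fibres are a main source of examples in this subject. They include compact group extensions, affine extensions with toral fibres, and the smooth $T,T^{-1}$ transformations with homogeneous fibres of \cite{DDKN,DDKN2}. Multiple mixing is understood when the fibre maps lie in a multiply mixing abelian action and the cocycle has a drift \cite{DDKN2,DQ}. For $\mathrm{PSL}_2(\R)$-valued cocycles, the Bernoulli property is studied in \cite{Dou}.

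For a non-abelian cocycle the fibres may be expanded faster than the base, and the stable and unstable directions may come arbitrarily close to each other. Theorem~\ref{thm:A} answers both parts of Question~\ref{q} affirmatively for the whole class in $\mathcal C^\infty$ regularity. We do not settle Question~\ref{q} for arbitrary diffeomorphisms.

\subsection{Large deviations for linear cocycles}
For a continuous cocycle over a hyperbolic system, subadditivity shows that $\|A^n\|$ is too large only on an exponentially small set. The problem is to bound the set where it is too small. Gou\"ezel and Stoyanov \cite{GS} did so in several cases, including locally constant cocycles and cocycles with stable and unstable holonomies which are either two-dimensional or pinching and twisting. Duarte, Klein and Poletti \cite{DKP} obtained uniform estimates near typical fibre-bunched cocycles. On the other hand, \cite[Theorem~A.3]{GS} gives continuous cocycles with arbitrarily slow large deviations.

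These results leave open the general fibre-bunched case, and they do not apply to a general smooth cocycle, which has no holonomies. Theorem~\ref{thm:C} covers both.

\subsection{Organisation of the paper}
Part~\ref{part:1} concerns multiple mixing. Section~\ref{sec:main} states the results, and Section~\ref{sec:mixing} proves Theorems~\ref{thm:A} and~\ref{thm:B} assuming Theorem~\ref{thm:C}. Part~\ref{part:2} proves Theorem~\ref{thm:C} and is independent of Part~\ref{part:1}. The letters $C,c$ denote positive constants which may change from line to line.

\part{Multiple mixing}\label{part:1}

\section{Main results}\label{sec:main}

A \emph{smooth measure} is a probability measure with a smooth positive density. A \emph{cocycle} over a map $T$ is an automorphism $A$ of a Riemannian vector bundle $\cE$ of rank $d$ which covers $T$. We write $A^n(x):\cE_x\to\cE_{T^nx}$ for its iterates. Its Lyapunov exponents for an ergodic measure $m$ are $\lambda_1\ge\dots\ge\lambda_d$.

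\begin{definition}
The cocycle $A$ has \emph{exponential large deviations} if, for every $1\le i\le d$ and $\epsilon>0$, there are $C,c>0$ such that
$$m\Big\{x:\Big|\tfrac1n\log\|\wed^iA^n(x)\|-(\lambda_1+\dots+\lambda_i)\Big|>\epsilon\Big\}\le Ce^{-cn}\quad\text{for all }n\ge1.$$
\end{definition}

\subsection{Exponential mixing of all orders for homogeneous extensions}

\begin{maintheorem}[Homogeneous extensions]\label{thm:A}
Let $T$ be a $\mathcal C^\infty$ Anosov diffeomorphism of a closed connected manifold $X$ preserving a smooth measure $m$. Let $G$ be a connected Lie group, $\Gamma$ a cocompact lattice, $\alpha$ an automorphism of $G$ with $\alpha(\Gamma)=\Gamma$, and $g:X\to G$ a $\mathcal C^\infty$ map. On $X\times G/\Gamma$ define
$$F(x,y):=\big(Tx,\,g(x)\alpha(y)\big)\quad\text{and}\quad\mu:=m\times\mathrm{Haar}.$$
If $(F,\mu)$ is exponentially mixing, then it is exponentially mixing of all orders, and every centred $\mathcal C^1$ observable satisfies the CLT.
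\end{maintheorem}

For semisimple fibres, the mixing hypothesis follows from the positivity of one exponent.

\begin{corollary}\label{cor}
In the setting of Theorem~\ref{thm:A}, suppose that $G$ is semisimple with finite centre and no compact factors, $\Gamma$ is irreducible and $\alpha$ is the identity. If the cocycle $\Ad\circ g$ has a positive Lyapunov exponent, then $(F,\mu)$ is exponentially mixing of all orders.
\end{corollary}

For $G=\mathrm{SL}_d(\R)$, a theorem of Viana \cite{V} gives this positivity on an open and dense set of maps $g$.

\subsection{A criterion for arbitrary diffeomorphisms}

\begin{maintheorem}[Criterion]\label{thm:B}
Let $F$ be a $\mathcal C^{1+\beta}$ diffeomorphism of a closed manifold, $\beta>0$, which is exponentially mixing with respect to a smooth measure $\mu$. If $DF$ has exponential large deviations, then $(F,\mu)$ is exponentially mixing of all orders.
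\end{maintheorem}

\subsection{Exponential large deviations for linear cocycles}
\emph{Unstable holonomies} for $A$ are isomorphisms $H_{xy}:\cE_x\to\cE_y$, defined and continuous for $x,y$ in the same local unstable set, such that
$$H_{yz}H_{xy}=H_{xz}\quad\text{and}\quad A(T^{-1}y)H_{T^{-1}x,T^{-1}y}=H_{xy}A(T^{-1}x).$$
Every fibre-bunched H\"older cocycle has them \cite{V}.

\begin{maintheorem}[Large deviations]\label{thm:C}
Let $\Lambda$ be a topologically mixing, locally maximal hyperbolic set of a $\mathcal C^\infty$ diffeomorphism $T$, and let $m$ be the equilibrium state of a H\"older potential on $\Lambda$. A cocycle $A$ has exponential large deviations with respect to $m$ in each of the following cases.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $A$ is $\mathcal C^\infty$ near $\Lambda$, the set $\Lambda$ is an attractor and $m$ is its SRB measure.
\item $A$ is $\mathcal C^\infty$ near $\Lambda$ and the unstable manifolds of $\Lambda$ are one-dimensional.
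\item $A$ is H\"older continuous and has unstable holonomies.
\end{enumerate}
\end{maintheorem}

Case (i) contains all $\mathcal C^\infty$ cocycles over a volume-preserving $\mathcal C^\infty$ Anosov diffeomorphism, in particular its derivative.

\section{Multiple mixing under Theorem~\ref{thm:C}}\label{sec:mixing}

We prove Theorem~\ref{thm:B} by showing that an exponentially small perturbation, applied at a single time, has an exponentially small effect on correlations. If the perturbation is random, the two-point estimate separates the next observation from all the earlier ones. Fix $L$ such that $\|DF^t\|\le e^{Lt}$ for $t\geq0$.

\subsection{Reduction to comparable gaps}
The following clustering argument is standard; compare \cite[Section~6]{BG}.

\begin{lemma}\label{lem:gaps}
Let $q\ge3$ and suppose that $(F,\mu)$ is exponentially mixing of all orders less than $q$. There is $Q$ such that \eqref{eq:mix} holds for the $q$-tuples having a gap larger than $Q\Delta$.
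\end{lemma}

\begin{proof}
Let $c$ be a common rate for the lower orders, and put $K:=\max\{2,2Lq^2/c\}$ and $Q:=K^q$. One of the $q$ intervals $(K^j\Delta,K^{j+1}\Delta]$, $0\le j<q$, contains none of the $q-1$ gaps. Cut the tuple at the gaps larger than $K^{j+1}\Delta$. This gives between $2$ and $q-1$ groups, each with fewer than $q$ times and of length at most $qK^j\Delta$.

Regard the product over each group as one observable. Lower-order mixing factorises the integral over the groups, with error
$$Ce^{Lq^2K^j\Delta-cK^{j+1}\Delta}\prod_i\|\phi_i\|_{\mathcal C^1}\le Ce^{-c\Delta/2}\prod_i\|\phi_i\|_{\mathcal C^1}.$$
Now apply lower-order mixing within each group.
\end{proof}

\subsection{Tails of the Oseledets splitting}
Let $E^u$ be the sum of the Oseledets spaces of $DF$ with positive exponent, and $E^{cs}$ the sum of the others. Let $\Pi^u,\Pi^{cs}$ be the associated projections.

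\begin{lemma}\label{lem:tails}
Suppose that $DF$ has exponential large deviations. For every $\epsilon>0$, outside a set of measure at most $Ce^{-c\ell}$,
\begin{equation}\label{eq:good}
\|\Pi^u\|,\ \|\Pi^{cs}\|\le e^{\epsilon\ell},\qquad\|DF^\ell|_{E^{cs}}\|\le e^{\epsilon\ell},\qquad\|(DF^\ell|_{E^u})^{-1}\|\le1.
\end{equation}
\end{lemma}

\begin{proof}
Write $A:=DF$ and $u:=\dim E^u$. The case $u=0$ is immediate. Since $\mu$ is smooth, $u<\dim M$. Put $\gamma:=\lambda_u-\lambda_{u+1}>0$. It suffices to prove the bounds with $C\epsilon$ in place of $\epsilon$, for small $\epsilon$.

Let $\mathcal G$ be the set of Oseledets regular $x$ such that, for all $n\ge\ell$, the logarithms of the singular values of $A^n(x)$, $A^n(F^{-n}x)$ and $A^{2n}(F^{-n}x)$ are within $\epsilon n$ of $n\lambda_i$, $n\lambda_i$ and $2n\lambda_i$, respectively. Its complement has measure at most $Ce^{-c\ell}$.

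Fix $x\in\mathcal G$. Let $V_n$ be the orthogonal complement of the $u$ most expanded singular directions of $A^n(x)$. Let $U_n$ be the image under $A^n(F^{-n}x)$ of its own $u$ most expanded directions. Consecutive terms of either sequence are within $Ce^{-\gamma n/2}$ of each other. Hence $V_\ell$ and $U_\ell$ are within $Ce^{-\gamma\ell/2}$ of their limits $E^{cs}(x)$ and $E^u(x)$.

The maps $\wed^uA^\ell(x)$ and $\wed^uA^\ell(F^{-\ell}x)$ have rank one up to a relative error $e^{-\gamma\ell/2}$. The norm of their product is at least $e^{-C\epsilon\ell}$ times the product of their norms. Therefore $|\det(U_\ell,V_\ell)|\ge e^{-C\epsilon\ell}$, the determinant being taken in orthonormal bases. The same bound follows for $(E^u,E^{cs})$, which controls the projections, and for $(E^u,V_\ell)$, which gives
$$|\det A^\ell|_{E^u}|\ge e^{-C\epsilon\ell}\|\wed^uA^\ell\|.$$
Dividing by $\|\wed^{u-1}A^\ell\|$ shows that $A^\ell$ expands every vector of $E^u$ by at least $e^{(\lambda_u-C\epsilon)\ell}\ge1$. If also $F^\ell x\in\mathcal G$, then for a unit vector $v\in E^{cs}(x)$,
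$$\|\wed^{u+1}A^\ell\|\ge e^{-C\epsilon\ell}\,|\det A^\ell|_{E^u}|\,|A^\ell v|.$$
Thus $|A^\ell v|\le e^{(\lambda_{u+1}+C\epsilon)\ell}\le e^{C\epsilon\ell}$.
\end{proof}

\subsection{Stability of correlations under a single perturbation}
Fix integers $\ell\geq1$ and $0\le I<J$, and a diffeomorphism $h$ of $M$. Put $f:=F^\ell$. The orbit $\bx(x)=(x_0,\dots,x_J)$ and the perturbed orbit $\tilde\bx(x)$ of a point $x$ are given by
$$x_j:=f^jx,\qquad\tilde x_j:=x_j\ \ (j\le I),\qquad\tilde x_j:=f^{j-I}h(x_I)\ \ (j>I).$$

\begin{proposition}\label{prop:stab}
Let $F$ and $\mu$ be as in Theorem~\ref{thm:B}. There is $b>L$, depending only on $F$, with the following property. For every $J$ there are $C,c>0$ such that, with $\rho:=e^{-b\ell}$,
$$\Big|\int\Phi(\bx)\,d\mu-\int\Phi(\tilde\bx)\,d\mu\Big|\le Ce^{-c\ell}$$
whenever $d_{\mathcal C^1}(h,\mathrm{id})\le\rho^2$ and $\Phi:M^{J+1}\to[-1,1]$ has Lipschitz constant at most $1/\rho$.
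\end{proposition}

\begin{proof}
Constants may depend on $J$, and we may assume that $\ell$ is large. Call $y$ \emph{good} if \eqref{eq:good} holds at $y,fy,\dots,f^Jy$ with $\epsilon=1/(2J+2)$.

Take a partition of unity $(\psi_a)$ whose supports have diameter at most $\rho$, with Lipschitz constants at most $C/\rho$. Let $\hat\psi_a$ be the indicator function of the $\rho$-neighbourhood of the support of $\psi_a$. We may arrange that $\sum_a\hat\psi_a\le C$. For $\ba=(a_0,\dots,a_J)$ put
$$\Psi_\ba(\bx):=\prod_j\psi_{a_j}(x_j)\quad\text{and}\quad\hat\Psi_\ba(\bx):=\prod_j\hat\psi_{a_j}(x_j).$$
Call $\ba$ \emph{good} if $\Psi_\ba(\bx(y))>0$ for some good $y$.

\step{1}{For every good $\ba$,}
\begin{equation}\label{eq:local}
\Big|\int(\Phi\Psi_\ba)(\bx)\,d\mu-\int(\Phi\Psi_\ba)(\tilde\bx)\,d\mu\Big|\le Ce^{-\ell}\int\hat\Psi_\ba(\bx)\,d\mu.
\end{equation}

Use exponential charts at the points $y_j:=f^jy$, and put $L_j:=Df(y_j)$. On balls of radius $10\rho$, the $j$-th steps of the two orbits have the form $L_j+e_j$ and $L_j+\tilde e_j$. The $\mathcal C^{1+\beta}$ norm of $f$ is at most exponential in $\ell$. So, if $b$ is large, we can cut off $e_j,\tilde e_j$ outside the balls of radius $5\rho$ to obtain global maps with
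$$\|De_j\|,\ \|D\tilde e_j\|\le e^{-3\ell}\quad\text{and}\quad\|e_j-\tilde e_j\|_\infty\le\rho e^{-3\ell}.$$
The cut-off does not affect the integrals in \eqref{eq:local}. For $\xi=(\xi_0,\dots,\xi_J)\in\prod_jT_{y_j}M$ define
$$\Theta(\xi):=\Big(\Pi^{cs}\xi_0,\ \Pi^u\xi_J,\ \big(\xi_{j+1}-L_j\xi_j-e_j(\xi_j)\big)_{j<J}\Big).$$
Define $\tilde\Theta$ in the same way with $\tilde e_j$, and let $\Theta_0$ be the linear map obtained by omitting the $e_j$.

To invert $\Theta_0$, solve for the $E^{cs}$ components forwards and for the $E^u$ components backwards. By \eqref{eq:good}, $\|\Theta_0^{-1}\|\le Ce^{\epsilon(J+1)\ell}\le e^\ell$. Hence $\Theta$ and $\tilde\Theta$ are diffeomorphisms, their Jacobians equal $(1+O(e^{-2\ell}))\det\Theta_0$, and
\begin{equation}\label{eq:shadow}
\|\Theta^{-1}-\tilde\Theta^{-1}\|_\infty\le C\rho e^{-2\ell}.
\end{equation}

The orbits are the sequences $\Theta^{-1}(z,0)$ with $z\in E^{cs}(y_0)\times E^u(y_J)$. The map sending $\xi$ to $\xi_0$ and the last $J$ components of $\Theta(\xi)$ has Jacobian one. Consequently, on the set of orbits, $d\xi_0=|\det D\Theta|^{-1}dz$. The same holds for $\tilde\Theta$. The density of $\mu$ in the first chart is constant up to a factor $1+O(\rho)$. Thus, for a common constant $\kappa_\ba$, the two integrals on the left of \eqref{eq:local} are
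$$\kappa_\ba\int(\Phi\Psi_\ba)(\Theta^{-1}(z,0))\,(1+O(e^{-2\ell}))\,dz$$
and the same expression with $\tilde\Theta$. By \eqref{eq:shadow}, the integrands differ by $O(e^{-2\ell})$, and both vanish unless $\hat\Psi_\ba(\Theta^{-1}(z,0))=1$. This proves \eqref{eq:local}.

\step{2}{Summation.}
Since $\sum_\ba\hat\Psi_\ba\le C$, the errors in \eqref{eq:local} add up to at most $Ce^{-\ell}$. By Lemma~\ref{lem:tails},
$$\sum_{\ba\text{ good}}\int\Psi_\ba(\bx)\,d\mu\ge1-Ce^{-c\ell}.$$
Step~1 with $\Phi=1$ gives the same bound for $\tilde\bx$. As $\sum_\ba\Psi_\ba=1$, the remaining $\ba$ contribute at most $Ce^{-c\ell}$ to either integral.
\end{proof}

\subsection{Proofs of the mixing results}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
We use induction on $q\ge3$. By Lemma~\ref{lem:gaps}, we may assume that $t_1=0$ and that all gaps lie in $[\Delta,Q\Delta]$. We may also assume that $\Delta$ is large and $\|\phi_i\|_{\mathcal C^1}\le1$. Put $\ell:=\lfloor\delta\Delta\rfloor$, with $\delta>0$ small and chosen below. Write $t_i=j_i\ell+r_i$ with $0\le r_i<\ell$. Then $J:=j_q$ is bounded independently of $\Delta$. Set
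$$I:=j_{q-1}\quad\text{and}\quad\Phi(\bx):=\prod_{i=1}^q\phi_i(F^{r_i}x_{j_i}).$$

Choose smooth vector fields $X_1,\dots,X_N$ spanning every tangent space, and let $h_v$ be the time-one map of $\sum v_iX_i$. Let $v$ be random, with a fixed smooth compactly supported density rescaled to a ball of radius $c\rho^2$. Proposition~\ref{prop:stab} applies to every $h_v$. The maps $v\mapsto h_v(z)$ are submersions near $0$, uniformly in $z$. So the law of $h_v(z)$ has a density $k_z$ with respect to $\mu$, and $\|k_z\|_{\mathcal C^1}\le C\rho^{-2(\dim M+1)}$. By two-point mixing, uniformly in $z$,
$$\mathbb E_v\,\phi_q\big(F^{t_q-I\ell}h_v(z)\big)=\mu\big(k_z\cdot\phi_q\circ F^{t_q-I\ell}\big)=\mu(\phi_q)+O\big(\rho^{-2(\dim M+1)}e^{-c\Delta}\big).$$
Choose $\delta$ so that the error is $O(e^{-c\Delta/2})$. The first $q-1$ factors of $\Phi(\tilde\bx)$ do not depend on $v$. Averaging Proposition~\ref{prop:stab} over $v$ therefore gives
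$$\mu\Big(\prod_{i\le q}\phi_i\circ F^{t_i}\Big)=\mu\Big(\prod_{i<q}\phi_i\circ F^{t_i}\Big)\mu(\phi_q)+O(e^{-c\Delta}),$$
with a new $c>0$. The induction hypothesis completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Identify each tangent space of $G/\Gamma$ with the Lie algebra $\mathfrak g$, by means of right-invariant vector fields. For $(v,w)\in T_xX\oplus\mathfrak g$,
$$DF(x,y)(v,w)=\big(DT(x)v,\ (Dg(x)v)\,g(x)^{-1}+\Ad(g(x))D\alpha\,w\big).$$
This does not depend on $y$. Hence $DF$ is the pull-back of a $\mathcal C^\infty$ cocycle over $T$ on $TX\oplus\mathfrak g$. The map $T$ is topologically mixing and $m$ is its SRB measure \cite{Bow}, so Theorem~\ref{thm:C}(i) shows that $DF$ has exponential large deviations. Apply Theorem~\ref{thm:B}, and then \cite[Theorem~1.1]{BG} for the CLT.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The action of $G$ on $G/\Gamma$ has a strong spectral gap \cite{KS}. By \cite[Theorem~1.1]{BEG} and mollification, there are $C,c>0$ such that
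$$\Big|\int\prod_{i=1}^q\varphi_i(g_iy)\,dy-\prod_{i=1}^q\int\varphi_i\Big|\le C\Big(\min_{i\ne j}\|\Ad(g_ig_j^{-1})\|\Big)^{-c}\prod_{i=1}^q\|\varphi_i\|_{\mathcal C^1}$$
for all $g_i\in G$ and $\varphi_i\in\mathcal C^1(G/\Gamma)$. Take $g_i:=g(T^{t_i-1}x)\cdots g(T^{t_1}x)$ and $\varphi_i:=\phi_i(T^{t_i}x,\cdot)$. By Theorem~\ref{thm:C}, the minimum is at least $e^{\lambda_1\Delta/2}$ outside a set of $x$ of measure $Ce^{-c\Delta}$. So, up to an exponentially small error, each $\phi_i$ can be replaced by its average over the fibres. Finally, $(T,m)$ is exponentially mixing \cite{Bow}, and hence exponentially mixing of all orders by Theorem~\ref{thm:A} with trivial $G$.
\end{proof}

\part{Large deviations}\label{part:2}

\subsection*{Sketch of the proof}
The main task is to bound $\|A^n\|$ from below. Let $S$ be the subspace of vectors growing at a rate smaller than $\lambda_1$. A vector can come very close to $S$ and then grow slowly for a long time. The proof avoids this in three steps.

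\step{1}{A maximal slow subbundle.}
Among the subbundles of $S$ which are smooth along an unstable disc, we choose one of maximal rank $k$, say $\mathcal L$. By maximality, a smooth subbundle $\mathcal W\supset\mathcal L$ of rank $k+1$ is almost nowhere contained in $S$. We follow the growth of the line $\mathcal W/\mathcal L$, instead of that of a vector. The idea comes from the maximal slow invariant subspace in the theory of random matrix products \cite{FK,H}.

\step{2}{Regular times.}
The forward images of $\mathcal L$ and $\mathcal W$ are described by smooth sections. Along \emph{every} orbit, these have normalised jets bounded away from zero at all but a fraction $O(1/r)$ of the times, where $r$ is the number of derivatives used. This estimate is in the spirit of Yomdin's theory \cite{Y}, and it takes the place of holonomies.

\step{3}{A martingale estimate.}
By compactness, at a regular time the line $\mathcal W/\mathcal L$ grows at almost the top rate over the next $N$ steps, except with small conditional probability. Azuma's inequality then gives an exponential bound.

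\smallskip
We treat cases (i) and (ii) of Theorem~\ref{thm:C} first. Case (iii) is simpler and is dealt with at the end.

\section{The symbolic model and the slow subspace}

\subsection{Pasts and futures}
We may assume that $\Lambda$ is infinite. A Markov partition of small diameter gives a mixing subshift of finite type $(\Sigma,\sigma)$ and a H\"older coding $\pi:\Sigma\to\Lambda$, and $m$ lifts to a Gibbs measure, also denoted by $m$ \cite{Bow}. We regard $A$ as a cocycle over $\sigma$.

The \emph{past} of $\omega\in\Sigma$ is $\omega^-:=(\omega_j)_{j\le0}$, and its \emph{future} is $\omega^+:=(\omega_j)_{j\ge0}$. Let $m^+$ be the law of the future. For a past $\eta$, put $\Sigma_\eta:=\{\omega:\omega^-=\eta\}$. Let $m_\eta$ be the probability measure on $\Sigma_\eta$ under which the future has law $m^+$ conditioned on $\omega_0=\eta_0$. As a measure on futures, it depends only on the symbol $\eta_0$. It has full support in $\Sigma_\eta$. We use two further properties.
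\begin{enumerate}[label=\textup{(P\arabic*)}]
\item Under $m_\eta$, given $\omega_1,\dots,\omega_t$, the law of $\sigma^t\omega$ has density at most $C$ with respect to $m_{\eta_t}$, where $\eta_t:=(\sigma^t\omega)^-$.
\item For every $\eta$, the measure $\pi_*m_\eta$ vanishes on the $\mathcal C^1$ hypersurfaces of the unstable manifold containing $\pi(\Sigma_\eta)$.
\end{enumerate}
Property (P1) is the Gibbs property. In case (i), $\pi_*m_\eta$ is absolutely continuous with respect to leaf volume. In case (ii), it has no atoms. This gives (P2).

\subsection{The slow subspace}
Let $p$ be the multiplicity of $\lambda_1$. For every $\omega$ define
$$S(\omega):=\Big\{v\in\cE_{\pi\omega}:\limsup_{n\to\infty}\tfrac1n\log|A^n(\omega)v|<\lambda_1\Big\}.$$
Then $A(\omega)S(\omega)=S(\sigma\omega)$. Let $s_n(\omega)$ be the smallest singular value of the map $\cE/S(\omega)\to\cE/S(\sigma^n\omega)$ induced by $A^n$, for the quotient norms.

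The next lemma is a form of Ruelle's perturbation theorem \cite[Theorem~4.1]{R}. It requires only that $A$ be H\"older continuous.

\begin{lemma}\label{lem:slow}
For $m^+$-almost every future, the following hold on the set of all $\omega$ having that future. The space $S(\omega)$ has codimension $p$ and depends continuously on $\omega$, and
$$\liminf_{n\to\infty}\ \inf_\omega\ \tfrac1n\log s_n(\omega)\ge\lambda_1.$$
\end{lemma}

\begin{proof}
Almost every future is that of an Oseledets regular point $\omega'$. Along its orbit, $\cE=V\oplus S$, where $V$ is the top Oseledets space. Let $\lambda'<\lambda_1$ bound the other exponents, and fix a small $\epsilon>0$. Choose Lyapunov norms in which $A$ multiplies lengths by at least $e^{\lambda_1-\epsilon}$ on $V$ and by at most $e^{\lambda'+\epsilon}$ on $S$. Give $V\oplus S$ the maximum norm. At time $j$ this norm is equivalent to the original one up to a factor $Ce^{\epsilon j}$.

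Let $\omega$ have the same future, and identify nearby fibres. Then $A(\sigma^j\omega)-A(\sigma^j\omega')$ is exponentially small in $j$, uniformly in $\omega$, also in the Lyapunov norms. Hence there is a time $j_0$, independent of $\omega$, after which the cones of aperture $1/2$ around $V$ and $S$ are respectively forward and backward invariant. Vectors staying in these cones are multiplied at each step by at least $e^{\lambda_1-2\epsilon}$ and by at most $e^{\lambda'+2\epsilon}$, respectively.

The pull-backs of $S(\sigma^n\omega')$ to time $j_0$ along the orbit of $\omega$ therefore converge, uniformly in $\omega$, to a subspace whose iterates stay in the cones around $S$. This subspace is $S(\sigma^{j_0}\omega)$, which proves the first two assertions. The iterates of $V(\sigma^{j_0}\omega')$ stay in the cones around $V$, so they are uniformly transverse to $S(\sigma^n\omega)$ in the Lyapunov norms. Thus $s_n(\omega)\ge ce^{(\lambda_1-4\epsilon)n}$, uniformly in $\omega$.
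\end{proof}

\section{Smooth sections along unstable discs}

\subsection{Discs and sections}
For each past $\eta$, let $D_\eta$ be an unstable disc of a fixed small radius, for an adapted metric, containing $\pi(\Sigma_\eta)$ near its centre. If the Markov partition is fine enough, then $T^{-1}D_{\eta_1}\subset D_\eta$ for every $\omega\in\Sigma_\eta$. We parametrise the discs by the Euclidean unit ball, so that the parametrisations depend continuously on $\eta$ in the $\mathcal C^\infty$ topology. In these coordinates the maps $T^{-n}:D_{\eta_n}\to D_\eta$ satisfy the standard bounds
\begin{equation}\label{eq:contract}
\|D^jT^{-n}\|\le C_j\theta^n\quad(j\ge1),
\end{equation}
where $\theta<1$ does not depend on $j$. Embed $\cE$ isometrically in a trivial bundle, so that sections become vector-valued functions on the unit ball. From now on, $L$ denotes a constant such that $\|\wed^iA^{\pm1}\|\le e^L$ for all $i$.

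\begin{definition}
An \emph{$i$-section} over $\eta$ is a section $v$ of $\wed^i\cE$ on $D_\eta$ whose non-zero values are decomposable. We write $v(\omega):=v(\pi\omega)$, and we denote by $[v(\omega)]$ the $i$-plane defined by a non-zero value. The section is \emph{slow at $\omega$} if $v(\omega)\in\wed^iS(\omega)$.
\end{definition}

We write $\|v\|_r$ for the $\mathcal C^r$ norm. We write $|j^rv(\omega)|$ for the largest norm of a derivative of order at most $r$ at $\pi\omega$. Given $\omega\in\Sigma_\eta$, the \emph{push-forwards} of $v$ are the $i$-sections over $\eta_t$ defined by
$$v_t(z):=\wed^iA^t(T^{-t}z)\,v(T^{-t}z).$$
The section $v_t$ depends only on $\omega_1,\dots,\omega_t$. It is slow at $\sigma^t\omega$ if and only if $v$ is slow at $\omega$.

\begin{lemma}\label{lem:zeros}
If $v$ is a $\mathcal C^r$ section over $\eta$, with $r\ge1$, then $m_\eta\{v=0,\ j^rv\ne0\}=0$.
\end{lemma}

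\begin{proof}
At such a point, some component of some derivative of order less than $r$ vanishes and has non-zero gradient. So the set is covered by countably many $\mathcal C^1$ hypersurfaces, and (P2) applies.
\end{proof}

\subsection{Regular times}
The following estimate holds along every orbit. It is essential that $C_0$ does not depend on $r$.

\begin{lemma}\label{lem:regular}
Put $C_0:=(2L+1)/|\log\theta|$. For every $r\ge1$ there are $\kappa_r,C_r>0$ with the following property. Let $v$ be a $\mathcal C^r$ $i$-section with $v(\omega)\ne0$. Call $t$ \emph{regular} for $v$ if
$$|j^{r-1}v_t(\sigma^t\omega)|\ge\kappa_r\|v_t\|_r.$$
Then the number of times $t\in[0,n)$ which are not regular is at most
$$\frac{C_0}r\,n+C_r\Big(1+\log\frac{\|v\|_r}{|v(\omega)|}\Big).$$
\end{lemma}

\begin{proof}
The set $T^{-N}D_{\eta_{t+N}}$ contains $\pi\sigma^t\omega$ and has diameter $O(\theta^N)$. On it, Taylor's formula gives
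$$|D^jv_t|\le C\big(|j^{r-1}v_t(\sigma^t\omega)|+\theta^{(r-j)N}\|v_t\|_r\big)\quad(0\le j\le r).$$
In the derivatives of $v_t\circ T^{-N}$, the term $D^jv_t$ is multiplied by $j$ derivatives of $T^{-N}$, each of which is $O(\theta^N)$ by \eqref{eq:contract}. The map $\wed^iA^N\circ T^{-N}$ is a product of $N$ factors of norm at most $e^L$, with uniformly bounded $\mathcal C^r$ norms. Therefore
$$\|v_{t+N}\|_r\le CN^re^{LN}\big(|j^{r-1}v_t(\sigma^t\omega)|+\theta^{rN}\|v_t\|_r\big),$$
where $C$ depends on $r$ but not on $N$. Fix $N$ with $2CN^r\le e^N$, and put $\kappa_r:=\theta^{rN}$. With $a_t:=\log\|v_t\|_r$, we obtain
$$a_{t+N}-a_t\le\begin{cases}(L+1)N&\text{for every }t,\\(L+1)N-rN|\log\theta|&\text{if $t$ is not regular.}\end{cases}$$
Sum over $0\le t<n$. The left side becomes $\sum_{n\le t<n+N}a_t-\sum_{0\le t<N}a_t$. We have $a_t\ge\log|v(\omega)|-Lt$ for every $t$, and $a_t\le a_0+O(1)$ for $t<N$. So the sum is at least
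$$-N\Big(Ln+\log\frac{\|v\|_r}{|v(\omega)|}+O(1)\Big).$$
Comparing the two bounds proves the lemma.
\end{proof}

\section{A maximal slow subbundle}

Let $k(r)$ be the largest $i\ge0$ for which some $\mathcal C^r$ $i$-section, over some past $\eta$, is non-zero and slow on a set of positive $m_\eta$-measure. By Lemma~\ref{lem:slow}, $k(r)\le d-p<d$. The sequence $k(r)$ is non-increasing. Hence there are $k$ and $r_0\ge1$ such that $k(r)=k$ for all $r\ge r_0$.

\subsection{Existence of a section which is slow almost everywhere}

\begin{lemma}\label{lem:exist}
For every $r$ there are a past $\eta$ and a nowhere vanishing $\mathcal C^r$ $k$-section over $\eta$ which is slow $m_\eta$-almost everywhere.
\end{lemma}

\begin{proof}
We may assume that $r\ge\max\{r_0,C_0\}$. Take a $\mathcal C^{r+1}$ $k$-section $v$, over some past, which is non-zero and slow on a set $E$ of positive measure. By the martingale convergence theorem, there is $\omega\in E$ for which the conditional measure of $E$ given $\omega_1,\dots,\omega_t$ tends to one. The Gibbs property also bounds the density in (P1) from below. So the set where $v_t$ is not slow has $m_{\eta_t}$-measure tending to zero.

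By Lemma~\ref{lem:regular}, applied with $r+1$, there are infinitely many regular times. Choose a subsequence of them along which the exceptional measures are summable, $\sigma^t\omega\to\omega_*$, and $v_t/\|v_t\|_{r+1}$ converges in $\mathcal C^r$. The limit is a $k$-section $v_*$ over $\eta_*:=\omega_*^-$, and $j^rv_*(\omega_*)\ne0$.

By the Borel--Cantelli lemma, for almost every future beginning with the last symbol of $\eta_*$, the section $v_t$ is eventually slow at the point with past $\eta_t$ and that future. Since $S$ is continuous in the past, by Lemma~\ref{lem:slow}, the section $v_*$ is slow $m_{\eta_*}$-almost everywhere.

The set $\{j^rv_*\ne0\}$ is open and non-empty in $\Sigma_{\eta_*}$, so it has positive measure. By Lemma~\ref{lem:zeros}, it contains a point $\omega'$ with $v_*(\omega')\ne0$. A sufficiently long push-forward of $v_*$ along $\omega'$ vanishes nowhere, and it is still slow almost everywhere.
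\end{proof}

\subsection{Growth of the quotient line}
An \emph{admissible pair} over $\eta$ consists of a $k$-section $v$ and a $(k+1)$-section $w$, both nowhere vanishing and of class $\mathcal C^r$, such that $[v]\subset[w]$ and $v$ is slow $m_\eta$-almost everywhere. Push-forwards of admissible pairs are admissible. For such a pair define
$$\gamma_n(\omega):=\log\frac{|\wed^{k+1}A^n(\omega)w(\omega)|}{|w(\omega)|}-\log\frac{|\wed^kA^n(\omega)v(\omega)|}{|v(\omega)|}.$$
This is the logarithm of the factor by which $A^n$ expands the quotient line $[w]/[v]$. In particular,
\begin{equation}\label{eq:gamma}
-Ln\le\gamma_n(\omega)\le\log\|A^n(\omega)\|.
\end{equation}

Suppose that $v$ is slow at $\omega$, and let $e$ be a unit vector of $[w(\omega)]$ orthogonal to $[v(\omega)]$. Then
\begin{equation}\label{eq:quot}
e^{\gamma_n(\omega)}\ge\dist\big(A^ne,S(\sigma^n\omega)\big)\ge s_n(\omega)\dist(e,S(\omega))=s_n(\omega)\,\frac{\dist(w(\omega),\wed^{k+1}S(\omega))}{|w(\omega)|}.
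\end{equation}

\begin{proposition}\label{prop:block}
Let $r>r_0$ and $\kappa,\epsilon>0$. There are $N,N'\ge1$ such that the following holds for every past $\eta$ and every admissible pair over $\eta$ with $\|v\|_r=\|w\|_r=1$. The set
$$B:=\big\{\omega\in\Sigma_\eta:\ |j^{r-1}v(\omega)|\ge\kappa,\ \ |j^{r-1}w(\omega)|\ge\kappa,\ \ \gamma_N(\omega)<(\lambda_1-2\epsilon)N\big\}$$
is contained in a set of $m_\eta$-measure at most $3\epsilon$ which is determined by $\omega_1,\dots,\omega_{N'}$.
\end{proposition}

\begin{proof}
\step{1}{There is $\tau>0$, independent of $\eta$, $v$ and $w$, such that}
\begin{align}
m_\eta\big\{|j^{r-1}w|\ge\kappa/2,\ \dist(w,\wed^{k+1}S)\le2\tau\big\}&\le\epsilon,\label{eq:w}\\
m_\eta\big\{|j^{r-1}v|\ge\kappa/2,\ |v|\le2\tau\big\}&\le\epsilon.\label{eq:v}
\end{align}

Suppose that \eqref{eq:w} fails along sequences $\tau^{(i)}\to0$, $\eta^{(i)}$ and $w^{(i)}$. Passing to a subsequence, we may assume that the pasts have the same last symbol and converge to some $\eta$, and that $w^{(i)}$ converges in $\mathcal C^{r-1}$ to a $(k+1)$-section $w$ over $\eta$. The futures which belong to infinitely many of the sets in \eqref{eq:w} have measure at least $\epsilon$. For almost all of them, Lemma~\ref{lem:slow} shows that $w$ is slow at the point with past $\eta$ and that future. Moreover $j^{r-1}w\ne0$ there, so $w\ne0$ almost everywhere on this set, by Lemma~\ref{lem:zeros}. This contradicts $k(r-1)=k$.

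If \eqref{eq:v} fails, the same argument produces a $\mathcal C^{r-1}$ section which vanishes and has non-zero $(r-1)$-jet on a set of positive measure. This contradicts Lemma~\ref{lem:zeros}.

\step{2}{Choice of $N$.}
By Lemma~\ref{lem:slow}, there is $N\ge1/\epsilon$ such that
$$m_\eta\big\{2\tau s_N<e^{(\lambda_1-\epsilon)N}\big\}\le\epsilon\quad\text{for every }\eta.$$
Let $B'$ be the union of this set, the two sets in Step~1, and the null set where $v$ is not slow. Then $m_\eta(B')\le3\epsilon$. If $\omega'\notin B'$ and both jets at $\omega'$ have size at least $\kappa/2$, then \eqref{eq:quot} and $|w|\le1$ give
\begin{equation}\label{eq:success}
|v(\omega')|\ge2\tau,\qquad|w(\omega')|\ge2\tau,\qquad\gamma_N(\omega')\ge(\lambda_1-\epsilon)N.
\end{equation}

\step{3}{Choice of $N'$.}
The jets $j^{r-1}v$ and $j^{r-1}w$ are uniformly Lipschitz. The function $\gamma_N$ is uniformly continuous where $|v|,|w|\ge\tau$, with a modulus independent of the pair. So we can choose $N'$ such that, whenever $\omega,\omega'\in\Sigma_\eta$ agree up to time $N'$, the jets at these two points differ by at most $\min\{\kappa/2,\tau\}$, and \eqref{eq:success} implies $\gamma_N(\omega)\ge\gamma_N(\omega')-1$.

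If $\omega\in B$, every such $\omega'$ lies in $B'$. Indeed, otherwise \eqref{eq:success} would hold and give $\gamma_N(\omega)\ge(\lambda_1-2\epsilon)N$. Thus the union of the cylinders of length $N'$ which meet $B$ is contained in $B'$.
\end{proof}

\section{Proof of Theorem~\ref{thm:C}}

The exterior powers of $A$ satisfy the same hypotheses as $A$. It therefore suffices to treat $\|A^n\|$.

\begin{proof}[Proof in cases \textup{(i)} and \textup{(ii)}]
Fix $\epsilon>0$. In this proof $C_1,C_2,C_3$ do not depend on $\epsilon$.

\step{1}{Upper deviations.}
Choose $N$ with $\frac1N\int\log\|A^N\|\,dm\le\lambda_1+\epsilon$. By subadditivity,
$$\log\|A^n\|\le\frac1N\sum_{t<n}\log\|A^N\circ\sigma^t\|+O(N).$$
Birkhoff sums of continuous functions have exponential large deviations for Gibbs measures \cite{Yo}. Hence $m\{\log\|A^n\|>(\lambda_1+2\epsilon)n\}\le Ce^{-cn}$.

\step{2}{Lower deviations on one unstable disc.}
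Choose $r>r_0$ with $C_0/r\le\epsilon$. Let $\eta$ and $v$ be given by Lemma~\ref{lem:exist}. Since $k<d$ and $D_\eta$ is contractible, there is a $\mathcal C^r$ section $e$ of $\cE$ which is nowhere in $[v]$. With $w:=v\wedge e$, the pair $(v,w)$ is admissible. Take $N,N'$ from Proposition~\ref{prop:block} with $\kappa=\kappa_r$.

Let $B_t\subset\Sigma_\eta$ be the event that $t$ is regular for both $v$ and $w$ but
\begin{equation}\label{eq:fail}
\gamma_{t+N}(\omega)-\gamma_t(\omega)<(\lambda_1-2\epsilon)N.
\end{equation}
The left side is the function $\gamma_N$ of the pair $(v_t,w_t)$, evaluated at $\sigma^t\omega$. Apply Proposition~\ref{prop:block} to the normalisations of $v_t$ and $w_t$, and use (P1). We find an event $\hat B_t\supset B_t$, determined by $\omega_1,\dots,\omega_{t+N'}$, such that
$$m_\eta(\hat B_t\mid\omega_1,\dots,\omega_t)\le C_1\epsilon.$$
Apply Azuma's inequality to each residue class of $t$ modulo $N'$. Outside a set of $m_\eta$-measure $Ce^{-cn}$, at most $2C_1\epsilon n$ of the events $\hat B_t$ with $t<n$ occur.

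The sections $v$ and $w$ vanish nowhere. So, by Lemma~\ref{lem:regular}, along every orbit at most $2\epsilon n+O(1)$ times $t<n$ fail to be regular for one of them. Hence, for large $n$ and outside the exceptional set, \eqref{eq:fail} holds for at most $C_2\epsilon n$ times $t<n$. At these times the left side of \eqref{eq:fail} is at least $-LN$.

Sum the increments $\gamma_{t+N}-\gamma_t$ over $t_1\le t<t_2$ and divide by $N$. The result is $\gamma_{t_2}-\gamma_{t_1}+O(N)$. By \eqref{eq:gamma} for the pair $(v_{t_1},w_{t_1})$, we conclude that, for large $n$ and outside a set of $m_\eta$-measure $Ce^{-cn}$,
\begin{equation}\label{eq:leaf}
\log\|A^{t_2-t_1}(\sigma^{t_1}\omega)\|\ge\lambda_1(t_2-t_1)-C_3\epsilon n\quad\text{for all }0\le t_1<t_2\le n.
\end{equation}

\step{3}{From one disc to the measure $m$.}
Since $A$ is H\"older continuous on $\Sigma$, there is an integer $K$, independent of $\epsilon$, with the following property. For large $n$, if $\omega$ and $\omega'$ agree at all coordinates $j\ge-Kn$, then $\|A^n(\omega)\|\le2\|A^n(\omega')\|$. Indeed, for large $K$ the two products differ by less than $e^{-Ln}$, and both have norm at least $e^{-Ln}$.

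Put $\epsilon':=C_3(K+3)\epsilon$ and $\mathcal D_n:=\{\log\|A^n\|\le(\lambda_1-\epsilon')n\}$. Let $\mathcal D_n'$ be the set of sequences which agree with an element of $\mathcal D_n$ at all coordinates $j\ge-Kn$. The event $\sigma^{-Kn}\mathcal D_n'$ depends only on the future. By topological mixing and the Gibbs property, there are $n_0$ and $c>0$ such that $\sigma^{n_0}_*m_\eta\ge c\,m$ on such events. Therefore
$$m(\mathcal D_n)\le m(\mathcal D_n')\le c^{-1}m_\eta\big(\sigma^{-n_0-Kn}\mathcal D_n'\big).$$
For large $n$, a point of the last set violates \eqref{eq:leaf} with $t_1=n_0+Kn$, $t_2=t_1+n$, and $(K+2)n$ in place of $n$. Thus $m(\mathcal D_n)\le Ce^{-cn}$. Since $\epsilon'$ is arbitrarily small, the proof is complete.
\end{proof}

\begin{proof}[Proof in case \textup{(iii)}]
Replace the $\mathcal C^r$ sections on $D_\eta$ by the sections on $\Sigma_\eta$ which are invariant under the unstable holonomies. Replace $\|\cdot\|_r$ by the supremum norm, and jets by values.

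Such a section is determined by its value at one point, and the class is preserved by push-forward. By continuity of the holonomies, the sections of norm one, over all pasts, form a compact equicontinuous family. They satisfy $|v|\ge\kappa$ everywhere, for a fixed $\kappa>0$. Thus every time is regular, and neither (P2) nor Lemmas~\ref{lem:zeros} and~\ref{lem:regular} are needed.

Define $k$ as the maximal rank in this class. The proofs of Lemma~\ref{lem:exist} and Proposition~\ref{prop:block}, and the three steps above, then apply with uniform convergence in place of $\mathcal C^r$ and $\mathcal C^{r-1}$ convergence. In Step~2 we take $e$ invariant under the holonomies.
\end{proof}

\begin{remark}
In cases (i) and (ii), an accuracy $\epsilon$ requires about $C_0/\epsilon$ derivatives, so the proof makes full use of $\mathcal C^\infty$ regularity. It also uses the product structure of the hyperbolic base, through Lemma~\ref{lem:slow}. This is why it does not apply to the derivative of an arbitrary diffeomorphism. By Theorem~\ref{thm:B}, a counterexample to Question~\ref{q} must have a derivative without exponential large deviations.
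\end{remark}

\end{document}
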